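\documentclass{scrartcl}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=0.95in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\title{Morphisms from Projective Space to Quadrics and Other Smooth Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{propb}{Proposition B}
\newtheorem*{corc}{Corollary C}
\newtheorem*{propd}{Proposition D}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Syz}{Syz}
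\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\maketitle

\begin{abstract}
We show that in characteristic zero there is a nonconstant morphism from $\PP^n$ to a smooth quadric of dimension $N$ if and only if $N\geq\lfloor 3n/2\rfloor$. The lower bound holds for every smooth hypersurface of degree at least $2$, and it comes from a sharp inequality for the grades of two sequences each of which is a non-minimal syzygy of the other. For hypersurfaces of degree at least $3$ we obtain stronger bounds, which are sharp in many cases.
\end{abstract}

\section{Introduction}\label{s:intro}

Let $Y\subset\PP^{N+1}$ be a smooth hypersurface of dimension $N$ and degree $d\geq 2$ over an algebraically closed field of characteristic $0$. If $Y$ contains a linear space of dimension $n\geq 1$, then $N\geq 2n$. For nonlinear morphisms $\PP^n\to Y$ this inequality can fail. The smooth quadric $Q^1$ is isomorphic to $\PP^1$, and the null-correlation bundle gives a finite morphism from $\PP^3$ to the Grassmannian $Q^4$ of lines in $\PP^3$. How small, then, can $N$ be if there is a nonconstant morphism $\PP^n\to Y$? In particular, which projective spaces map nontrivially to which quadrics?

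The case $N=n$ belongs to the problem of Remmert and Van de Ven. Lazarsfeld \cite{Laz} solved that problem by showing that a smooth positive-dimensional image of $\PP^n$ is a projective space, so $N>n$ as soon as $n\geq 2$. Analogues for surjections from quadrics and other homogeneous spaces are due to Paranjape and Srinivas \cite{PS} and to Hwang and Mok \cite{HM}. For morphisms that need not be surjective, Tango \cite{T1,T2} used Chern classes to restrict maps from $\PP^n$ to Grassmannians, and his method has been extended to other homogeneous targets \cite{MOS,Ku}. To our knowledge, the range $n<N<2n$ has remained undecided even for quadrics. Our main result (Theorem A) settles it for quadrics (Corollary C) and gives the same obstruction for all hypersurfaces.

The answer cannot be read off from Chow rings, because it depends on the characteristic. In characteristic $2$ the identity $\sum x_i^2y_i^2=(\sum x_iy_i)^2$ defines a finite morphism $\PP^n\to Q^n$ for every odd $n$. In our argument the characteristic enters only through Euler's formula for homogeneous polynomials. The argument applies to singular hypersurfaces as well.

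\begin{thma}
Let $f:\PP^n\to\PP^{n+c}$ be a nonconstant morphism whose image lies in a hypersurface $Y$ of degree $d\geq 2$. If $n\geq 2c$, then $f^{-1}(\Sing Y)$ is nonempty of dimension at least $n-2c$. In particular, if $Y$ is smooth of dimension $N$, then $N\geq\lfloor 3n/2\rfloor$.
\end{thma}

We deduce this from Theorem \ref{thm:grades}, a statement about an arbitrary Noetherian ring $S$ with a proper ideal $\fm$. Suppose that $a,b\in S^m$, that $b$ is a linear combination of syzygies of $a$ with coefficients in $\fm$, and that the same holds with $a$ and $b$ exchanged. Then
\begin{equation}\label{eq:main}
\grade(a)+\grade(b)+\grade(a,b)\leq 2m .
\end{equation}
To obtain Theorem A we take for $a$ the forms defining $f$, and for $b$ the pullbacks of the partial derivatives of an equation of $Y$. A variant shows that forms of positive degree satisfying a homogeneous identity $g_1h_1+\cdots+g_rh_r=0$ generate an ideal of height at most $4r/3$ (Corollary \ref{cor:products}), where Krull's theorem gives $2r$.

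The proof uses Koszul matrix factorizations \cite{Ei,BGS} and the standard description of their endomorphisms as a Clifford algebra (see for instance \cite{Dy}). Three other ideas in it have precedents. Bounding the length of a free complex from below by a height, in the setting of differential modules, is the subject of the class inequality of Avramov, Buchweitz and Iyengar \cite{ABI}. Extracting a bound from a tensor square is familiar from Walker's work \cite{W}. Producing Koszul cycles by differentiation goes back at least to Herzog \cite{He}. We do not need the results of these papers. The key step here is a truncation argument (Proposition \ref{prop:short}), which turns the vanishing of higher Koszul homology into a map from a short free complex to the matrix factorization.

To see that Theorem A is optimal, we combine copies of one toric example.

\begin{propb}
Let $n\geq 1$ and $d\geq 2$. For every $N\geq 2n-\lfloor (n+1)/d\rfloor$ there is a smooth hypersurface $Y$ of degree $d$ and dimension $N$ admitting a nonconstant morphism $\PP^n\to Y$.
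\end{propb}

For $d=2$ the two bounds meet.

\begin{corc}
For $n\geq 1$, there is a nonconstant morphism $\PP^n\to Q^N$ if and only if $N\geq\lfloor 3n/2\rfloor$.
\end{corc}

Thus $\PP^n$ maps nontrivially to $Q^{n+1}$ only for $n\leq 3$. The first case excluded, that of $\PP^4$ and $Q^5$, is of interest for vector bundles. In characteristic $2$, Tango's rank $2$ bundle on $\PP^5$ \cite{T2} is a pullback of a Cayley bundle \cite{Ot} on $Q^5$. Corollary C shows that in characteristic $0$ no such construction is available even on $\PP^4$.

When $d\geq 3$ the truncation can be carried further for degree reasons, and the lower bound improves.

\begin{propd}
Let $Y$ be a smooth hypersurface of degree $d\geq 3$ and dimension $N$, and let $f:\PP^n\to Y$ be a nonconstant morphism with $f^*\cO_Y(1)\cong\cO_{\PP^n}(e)$. Then
\[
2n-N\leq\frac{(n+1)(e-1)}{(d-1)e-1}.
\]
In particular, $N\geq 2n-\lfloor n/(d-1)\rfloor$.
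\end{propd}

If $jd-1\leq n<(j+1)(d-1)$ for an integer $j\geq 0$, Propositions B and D show that the least possible $N$ is exactly $2n-j$. We do not determine it for the remaining pairs $(n,d)$ with $d\geq 3$. The first case left open is whether $\PP^4$ maps nontrivially to some smooth cubic sixfold.

\section{Preliminaries}\label{s:prelim}

Varieties and polynomial rings are over an algebraically closed field $\bk$ of characteristic $0$, except in Remark \ref{rmk:charp}. Unless it is specified further, $S$ denotes a commutative Noetherian ring and $\fm\subsetneq S$ an ideal. For $a=(a_1,\dots,a_m)$ with entries in $\fm$ we put
\[
\Syz(a)=\Big\{b\in S^m:\ \sum a_ib_i=0\Big\},
\]
and we write $\grade(a)$ for the maximal length of a regular sequence in the ideal generated by the $a_i$. In a polynomial ring this is the height $\hgt(a)$ of that ideal.

Let $\Lambda=\bigoplus\Lambda^i$ be the exterior algebra over $S$ on generators $\theta_1,\dots,\theta_m$. We identify $b\in S^m$ with $\sum b_i\theta_i\in\Lambda^1$. We also write $\theta_i$ for the operator of left multiplication by $\theta_i$, and $\iota_i$ for the odd derivation sending $\theta_i$ to $1$ and the other generators to $0$. These $2m$ operators have square zero and anticommute, except that $\iota_i\theta_i+\theta_i\iota_i=1$. The operator $\iota_a=\sum a_i\iota_i$ makes $\Lambda$ the Koszul complex of $a$. The only result from homological algebra that we need is the depth sensitivity of this complex.

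\begin{thm}[{\cite[Theorem 1.6.17]{BH}}]\label{thm:koszul}
We have $H_i(\Lambda,\iota_a)=0$ for all $i>m-\grade(a)$.
\end{thm}

Suppose now that $a$ and $b$ have entries in $\fm$ and that $b\in\Syz(a)$. The odd operator
\[
\delta_{a,b}=\sum_{i=1}^m(a_i\iota_i+b_i\theta_i)=\iota_a+b\wedge(-)
\]
has square $\sum a_ib_i=0$. Let $\langle\ ,\ \rangle$ be the symmetric bilinear form on $\Lambda$ for which the ordered monomials in the $\theta_i$ are orthonormal. Since $\iota_i$ and $\theta_i$ are adjoint, so are $\delta_{a,b}$ and $\delta_{b,a}$.

\begin{dfn}
A \emph{frame of length $s$} for $(a,b)$ consists of a complex
\[
T:\qquad 0\to T^0\xrightarrow{\ \partial\ }T^1\xrightarrow{\ \partial\ }\cdots\xrightarrow{\ \partial\ }T^s\to 0
\]
of finitely generated free modules, with $T^0=S$ and $\partial T\subseteq\fm T$, and an $S$-linear map $\varphi:\bigoplus T^i\to\Lambda$ which preserves parity and satisfies $\delta_{a,b}\,\varphi=\varphi\,\partial$. We call $\varphi(1)$ the \emph{initial element} of the frame.
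\end{dfn}

The modules $T^i$ with $i>0$ may be zero, and $\varphi$ is not required to preserve degrees.

We will compare frames for $(a,b)$ and $(b,a)$ inside the $\mathbb{Z}/2$-graded algebra $E=\End_S(\Lambda)$. It carries the odd derivation
\[
D(u)=\delta_{a,b}\,u-(-1)^{|u|}u\,\delta_{a,b}
\]
and the supertrace $\str:E\to S$, which is the trace of the diagonal block on $\Lambda^{\mathrm{even}}$ minus the trace of the diagonal block on $\Lambda^{\mathrm{odd}}$. For $I,J\subseteq\{1,\dots,m\}$ let $\theta_I$ and $\iota_J$ be the products of the corresponding operators in increasing order. Let $E_p$ be the span of the operators $\theta_I\iota_J$ with $|I|+|J|=p$. The following facts are standard.

\begin{lma}\label{lma:end}
\leavevmode
\begin{itemize}
\item[(i)] The $\theta_I\iota_J$ form a basis of $E$, and $(E_\bullet,D)$ is isomorphic to the Koszul complex of the sequence $(a,b)$ of length $2m$.
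\item[(ii)] The supertrace vanishes on $E_p$ for $p<2m$.
\end{itemize}
\end{lma}

\begin{proof}
The operator $P=\prod_i\iota_i\theta_i$ is the projection onto $\Lambda^0$. Up to sign, the operators $\theta_IP\iota_J$ are therefore the matrix units of $E$, so the $\theta_i$ and $\iota_i$ generate $E$ as an algebra. By the commutation relations, the $4^m$ elements $\theta_I\iota_J$ span $E$. As $E$ is free of rank $4^m$, they form a basis. We have $D(\theta_i)=a_i$ and $D(\iota_i)=b_i$. Hence $D$ acts on an ordered monomial by replacing one factor at a time with the corresponding scalar, with alternating signs. This is the Koszul differential, which proves (i).

If $I\neq J$, the matrix of $\theta_I\iota_J$ in the monomial basis has zero diagonal. If $I=J$, the operator is, up to sign, the projection onto the span of the monomials divisible by $\theta_I$. Unless $|I|=m$, exactly half of these monomials are even. This proves (ii).
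\end{proof}

\section{Non-minimal syzygies}\label{s:syz}

In this section we prove \eqref{eq:main} and deduce Theorem A. We first show that frames for $(a,b)$ and $(b,a)$ whose initial elements pair nontrivially modulo $\fm$ cannot both be short.

\begin{prop}\label{prop:long}
Let $a,b\in S^m$ have entries in $\fm$, with $b\in\Syz(a)$. Let $(T,\varphi)$ be a frame of length $s$ for $(a,b)$, and let $(T',\psi)$ be a frame of length $s'$ for $(b,a)$. If $\langle\varphi(1),\psi(1)\rangle\notin\fm$, then
\[
s+s'\geq\grade(a,b).
\]
\end{prop}

\begin{proof}
Give $G=T\otimes_ST'$ the total grading and the differential
\[
\partial_G(t\otimes t')=\partial t\otimes t'-(-1)^{|t|+|t'|}\,t\otimes\partial t'.
\]
Then $G$ is a complex of free modules in degrees $0,\dots,s+s'$, and $\partial_GG\subseteq\fm G$. Define $\Phi:G\to E$ by
\[
\Phi(t\otimes t')(y)=\langle\psi(t'),y\rangle\,\varphi(t)\qquad(y\in\Lambda).
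\]
The operator $\Phi(t\otimes t')$ has parity $|t|+|t'|$. Since $\delta_{b,a}$ is adjoint to $\delta_{a,b}$, the definition of a frame gives
\[
\delta_{a,b}\,\Phi(t\otimes t')=\Phi(\partial t\otimes t'),\qquad
\Phi(t\otimes t')\,\delta_{a,b}=\Phi(t\otimes\partial t').
\]
Therefore $D\Phi=\Phi\partial_G$. Let $\Phi_j:G^j\to E_{2m-j}$ be the restriction of $\Phi$ to $G^j$ followed by the projection onto $E_{2m-j}$. Because $D(E_p)\subseteq E_{p-1}$, we have $D\Phi_j=\Phi_{j+1}\partial_G$.

Assume that $s+s'<\grade(a,b)$. By Lemma \ref{lma:end}(i) and Theorem \ref{thm:koszul}, the complex $E_\bullet$ is exact at $E_{2m-j}$ for $0\leq j\leq s+s'$. We construct linear maps $\sigma_j:G^j\to E_{2m-j+1}$ satisfying
\begin{equation}\label{eq:homotopy}
\Phi_j=D\sigma_j+\sigma_{j+1}\partial_G
\end{equation}
by descending induction, starting with $\sigma_j=0$ for $j>s+s'$. If \eqref{eq:homotopy} holds for $j+1$, then
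\[
D(\Phi_j-\sigma_{j+1}\partial_G)=(\Phi_{j+1}-D\sigma_{j+1})\partial_G=\sigma_{j+2}\partial_G^2=0 .
\]
So $\sigma_j$ exists, by exactness and the freeness of $G^j$.

Since $E_{2m+1}=0$, the case $j=0$ of \eqref{eq:homotopy} shows that $\Phi_0(1\otimes 1)=\sigma_1\partial_G(1\otimes 1)\in\fm E_{2m}$. As $\varphi(1)$ and $\psi(1)$ are even, Lemma \ref{lma:end}(ii) gives
\[
\langle\varphi(1),\psi(1)\rangle=\str\Phi(1\otimes 1)=\str\Phi_0(1\otimes 1)\in\fm ,
\]
contrary to the hypothesis.
\end{proof}

On the other hand, a non-minimal syzygy always has a short frame.

\begin{prop}\label{prop:short}
Let $a\in S^m$ have entries in $\fm$, and let $b\in\fm\Syz(a)$. Then $(a,b)$ has a frame of length $m-\grade(a)$ whose initial element is congruent to $1$ modulo $\fm\Lambda$.
\end{prop}

\begin{proof}
Put $s=m-\grade(a)$ and $\delta=\delta_{a,b}$. Write $b=\sum_{v=1}^rx_vz_v$ with $x_v\in\fm$ and $z_v\in\Syz(a)\subseteq\Lambda^1$. Let $C$ be the exterior algebra over $S$ on generators $\eta_1,\dots,\eta_r$ of degree $1$, and let $\partial$ be left multiplication by $\sum x_v\eta_v$. Let $\varphi:C\to\Lambda$ be the algebra homomorphism with $\varphi(\eta_v)=z_v$. The derivation $\iota_a$ kills every $z_v$, hence the whole image of $\varphi$. Since $\varphi(\sum x_v\eta_v)=b$, the map $\varphi$ has the following properties:
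\begin{itemize}
\item[(i)] $\varphi$ is $S$-linear, preserves parity, and satisfies $\delta\varphi=\varphi\partial$;
\item[(ii)] $\varphi(C^i)\subseteq\Lambda^{\geq i}$ for all $i$;
\item[(iii)] $\varphi(1)\equiv 1$ modulo $\fm\Lambda$.
\end{itemize}
We modify $\varphi$, keeping (i)--(iii), until it vanishes on $C^{>s}$.

Suppose that $\varphi$ satisfies (i)--(iii) and vanishes on $C^{>j}$ for some $j>s$. Let $\eta$ be a monomial of degree $j$ in $C$, and put $y=\varphi(\eta)$. Then $y$ lies in $\Lambda^{\geq j}$, has parity $j$, and satisfies $\delta y=\varphi(\partial\eta)=0$. If $y\neq 0$, let $y_i\in\Lambda^i$ be its nonzero component of lowest degree. The component of $\delta y$ in $\Lambda^{i-1}$ is $\iota_ay_i$, so $y_i$ is a Koszul cycle. As $i\geq j>s$, Theorem \ref{thm:koszul} gives $w\in\Lambda^{i+1}$ with $\iota_aw=y_i$. Then
\begin{equation}\label{eq:step}
y-\delta w=(y-y_i)-b\wedge w
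\end{equation}
is a $\delta$-cycle of parity $j$ in $\Lambda^{\geq i+2}$. Repeating this finitely many times, we find $\sigma(\eta)\in\Lambda^{\geq j+1}$, of parity $j+1$, with $\delta\sigma(\eta)=\varphi(\eta)$.

Extend $\sigma$ linearly to $C^j$ and by zero to the other graded pieces of $C$, and put
\begin{equation}\label{eq:modify}
\varphi'=\varphi-\delta\sigma-\sigma\partial .
\end{equation}
This map satisfies (i), because $\delta^2=0$ and $\partial^2=0$. It vanishes on $C^{\geq j}$ and agrees with $\varphi$ on $C^{<j-1}$. On $C^{j-1}$ it differs from $\varphi$ by $\sigma\partial$, whose values lie in $\fm\Lambda^{\geq j+1}$. So $\varphi'$ satisfies (ii) and (iii) too.

By descending induction we reach a map which satisfies (i)--(iii) and vanishes on $C^{>s}$. It factors through the complex $T=C/C^{>s}$, and this is the required frame.
\end{proof}

\begin{thm}\label{thm:grades}
Let $S$ be a Noetherian ring and $\fm\subsetneq S$ an ideal. Let $a,b\in S^m$ have entries in $\fm$, and suppose that $b\in\fm\Syz(a)$ and $a\in\fm\Syz(b)$. Then
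\[
\grade(a)+\grade(b)+\grade(a,b)\leq 2m .
\]
\end{thm}

\begin{proof}
Proposition \ref{prop:short} gives frames for $(a,b)$ and $(b,a)$ of lengths $m-\grade(a)$ and $m-\grade(b)$. The pairing of their initial elements is congruent to $1$ modulo $\fm$, so Proposition \ref{prop:long} applies.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $S=\bk[x_0,\dots,x_n]$, let $\fm=(x_0,\dots,x_n)$, and put $m=n+c+1$. The morphism $f$ is given by forms $a_1,\dots,a_m$ of some degree $e\geq 1$ with no common zero in $\PP^n$. Let $F$ be an equation of $Y$, let $F_1,\dots,F_m$ be its partial derivatives, and put $b_i=F_i(a_1,\dots,a_m)$. The $b_i$ are forms of degree $t=(d-1)e\geq 1$, and their common zero locus is $f^{-1}(\Sing Y)$.

Since $F(a)=0$, Euler's formula for $F$ gives $\sum a_ib_i=0$. Differentiating first $F(a)=0$ and then $\sum a_ib_i=0$, we obtain
\[
\sum_ib_i\frac{\partial a_i}{\partial x_v}=0\qquad\text{and}\qquad\sum_ia_i\frac{\partial b_i}{\partial x_v}=0\qquad(0\leq v\leq n).
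\]
Euler's formula for the $a_i$ and the $b_i$ now shows that
\begin{equation}\label{eq:euler}
a=\frac1e\sum_vx_v\frac{\partial a}{\partial x_v}\in\fm\Syz(b),\qquad
b=\frac1t\sum_vx_v\frac{\partial b}{\partial x_v}\in\fm\Syz(a).
\end{equation}
As $\hgt(a)=\hgt(a,b)=n+1$, Theorem \ref{thm:grades} yields
\[
\hgt(b)\leq 2m-2(n+1)=2c ,
\]
which is the first assertion. If $Y$ is smooth of dimension $N=n+c-1$, it follows that $n\leq 2c-1$. This says that $2N\geq 3n-1$, or equivalently that $N\geq\lfloor 3n/2\rfloor$.
\end{proof}

For quadratic identities we may allow forms of different degrees. Euler's formula then recovers the given syzygy only up to a Koszul boundary, which changes the initial elements of the frames.

\begin{cor}\label{cor:products}
Let $g_i,h_i\in\bk[x_0,\dots,x_n]$, for $1\leq i\leq r$, be forms of positive degrees $\alpha_i,\beta_i$, where $\alpha_i+\beta_i=\ell$ is independent of $i$. If $\sum g_ih_i=0$, then
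\[
\hgt(g_1,\dots,g_r,h_1,\dots,h_r)\leq 4r/3 .
\]
\end{cor}

\begin{proof}
Let $S$ and $\fm$ be as in the previous proof, and let $\gamma$ be the height in question. Put $a=(g,h)$ and $b=(h,g)$ in $S^{2r}$. Call the generators of $\Lambda$ $\theta_1,\dots,\theta_r,\theta_1',\dots,\theta_r'$, so that $\iota_a\theta_i=g_i$, $\iota_a\theta_i'=h_i$ and $b=\sum(h_i\theta_i+g_i\theta_i')$. Differentiating $\sum g_ih_i=0$ shows that each $\partial b/\partial x_v$ lies in $\Syz(a)$. Hence $\fm\Syz(a)$ contains
\[
z=\frac2\ell\sum_vx_v\frac{\partial b}{\partial x_v}=b+\sum_i\varepsilon_i\,\iota_a(\theta_i\theta_i'),
\qquad\text{where }\ \varepsilon_i=\frac{\alpha_i-\beta_i}{\ell}.
\]
The even element $u=\prod_i(1+\varepsilon_i\theta_i\theta_i')$ of $\Lambda$ satisfies $\iota_au=(z-b)\wedge u$. Therefore
\[
\delta_{a,b}(u\wedge y)=u\wedge\delta_{a,z}(y)\qquad(y\in\Lambda).
\]
Apply Proposition \ref{prop:short} to $(a,z)$ and multiply the resulting map by $u$. This gives a frame of length $2r-\gamma$ for $(a,b)$ whose initial element is congruent to $u$ modulo $\fm\Lambda$. Exchanging $g$ and $h$ gives a frame of the same length for $(b,a)$ whose initial element is congruent to $u'=\prod_i(1-\varepsilon_i\theta_i\theta_i')$. Now
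\[
\langle u,u'\rangle=\prod_i(1-\varepsilon_i^2)=\prod_i\frac{4\alpha_i\beta_i}{\ell^2}
\]
is a nonzero constant, so Proposition \ref{prop:long} gives $2(2r-\gamma)\geq\gamma$.
\end{proof}

Equality holds for the identity $x^2\cdot y^2-z^2\cdot w^2-(xy-zw)(xy+zw)=0$, and for sums of copies of it in disjoint sets of variables.

\begin{rmk}\label{rmk:charp}
Theorem \ref{thm:grades} has no restriction on the characteristic, so the proof of Theorem A is valid in characteristic $p$ when $p$ does not divide $(d-1)e$. In particular, if a nonconstant morphism $f:\PP^n\to Q^N$ with $N<\lfloor 3n/2\rfloor$ exists in characteristic $p$, then $f^*\cO(1)$ has degree divisible by $p$. Corollary \ref{cor:products} fails in every positive characteristic: for $q=\sum_{i=1}^jx_iy_i$, the identity $\sum x_i^py_i^p-q\cdot q^{p-1}=0$ has $j+1$ terms, and its factors generate an ideal of height $2j$.
\end{rmk}

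\section{Sharpness}\label{s:sharp}

It remains to construct the examples of Proposition B, to deduce Corollary C, and to prove Proposition D.

\subsection{Examples of morphisms}

Call a form \emph{nondegenerate} if its partial derivatives vanish simultaneously only at the origin, that is, if it defines a smooth projective hypersurface. A sum of nondegenerate forms of the same degree in disjoint sets of variables is nondegenerate.

\begin{lma}\label{lma:block}
For each $d\geq 2$ there are a nondegenerate form $F$ of degree $d$ in $2d-1$ variables, and forms $a_1,\dots,a_{2d-1}$ of degree $d$ in $d$ variables with no nontrivial common zero, such that $F(a)=0$.
\end{lma}

\begin{proof}
Use coordinates $u_1,\dots,u_d,z,y_1,\dots,y_{d-2}$ on $\PP^{2d-2}$, and put
\[
F_0=u_1\cdots u_d-z^d,\qquad F=F_0+\sum_{j=1}^{d-2}y_jG_j ,
\]
where the $G_j$ are general forms of degree $d-1$ in all the coordinates. Then $F$ vanishes on
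\[
a=(x_1^d,\dots,x_d^d,\ x_1\cdots x_d,\ 0,\dots,0).
\]
For $d=2$ the form $F$ defines a smooth conic, so let $d\geq 3$. By Bertini's theorem the hypersurface $F=0$ is smooth away from $B=\{y_1=\cdots=y_{d-2}=F_0=0\}$. At a singular point on $B$, all the $G_j$ and all the partial derivatives of $F_0$ vanish. The second condition says that $z$ and at least two of the $u_i$ are zero, so it defines a subset of $B$ of dimension $d-3$. The $d-2$ general forms $G_j$ have no common zero on this subset. Hence $F$ is nondegenerate.
\end{proof}

\begin{proof}[Proof of Proposition B]
Put $j=\lfloor(n+1)/d\rfloor$. Divide the $n+1$ coordinates of $\PP^n$ into $j$ groups of size $d$ and $n+1-jd$ single coordinates. To each group attach a copy of the pair $(F,a)$ of Lemma \ref{lma:block}. To each single coordinate $x$ attach the nondegenerate form $u^d-v^d$ in two new variables, with its zero $(x^d,x^d)$. The sum of all these forms is nondegenerate in
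\[
j(2d-1)+2(n+1-jd)=2n+2-j
\]
variables, so it defines a smooth hypersurface of dimension $2n-j$. The chosen zeros together define a morphism from $\PP^n$ to this hypersurface under which $\cO(1)$ pulls back to $\cO(d)$. To increase the dimension by one, add the $d$-th power of a new variable to the equation, and set that variable equal to zero in the morphism.
\end{proof}

\begin{proof}[Proof of Corollary C]
Necessity is Theorem A. Sufficiency is the case $d=2$ of Proposition B, because $2n-\lfloor(n+1)/2\rfloor=\lfloor 3n/2\rfloor$ and all smooth quadrics of a given dimension are isomorphic.
\end{proof}

\begin{rmk}
The first assertion of Theorem A is sharp whenever $n\geq 2c\geq 2$. Send each of $c$ pairs of coordinates $(x,y)$ to $(x^2,y^2,xy)$, and send each remaining coordinate to its square. The resulting morphism $f:\PP^n\to\PP^{n+c}$ has image in a quadric $Y$ of rank $3c$, and $f^{-1}(\Sing Y)$ is a linear space of dimension $n-2c$.

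Conversely, a quadric containing the image of any nonconstant morphism $\PP^n\to\PP^{n+c}$ has rank at most $3c$. This is clear if $n<2c$. Otherwise Theorem A, together with the finiteness of the morphism, shows that the vertex has dimension at least $n-2c$.
\end{rmk}

\subsection{Hypersurfaces of higher degree}

From now on $S=\bk[x_0,\dots,x_n]$ and $\fm=(x_0,\dots,x_n)$. The proof of Proposition \ref{prop:short} used the vanishing of Koszul homology in high homological degree. We now use its vanishing in high polynomial degree instead.

\begin{lma}\label{lma:degree}
Let $a_1,\dots,a_m$ be forms of degree $e\geq 1$ with no common zero in $\PP^n$, and let $\nu>(n+1)(e-1)$ be an integer. Then every $\iota_a$-cycle in $\fm^\nu\Lambda^i$ has the form $\iota_aw$ with $w\in\fm^{\nu-e}\Lambda^{i+1}$.
\end{lma}

\begin{proof}
Note that $\nu\geq e$. After a constant change of basis of $S^m$ we may assume that $a_1,\dots,a_{n+1}$ is a regular sequence. The quotient $A=S/(a_1,\dots,a_{n+1})$ vanishes in degrees above $(n+1)(e-1)$. The natural map from $(\Lambda,\iota_a)$ to the Koszul complex of $a_{n+2},\dots,a_m$ over $A$ is a quasi-isomorphism, and it kills $\fm^\nu\Lambda$. So every cycle in $\fm^\nu\Lambda^i$ is a boundary. Since $\iota_a$ raises the degrees of coefficients by exactly $e$, a preimage can be chosen in $\fm^{\nu-e}\Lambda^{i+1}$.
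\end{proof}

\begin{proof}[Proof of Proposition D]
Let $a$ and $b$ be as in the proof of Theorem A. Here $m=N+2$, the $b_i$ have degree $t=(d-1)e\geq 2e$, and $\hgt(b)=n+1$ because $Y$ is smooth. Put
\[
s=\left\lfloor\frac{(n+1)(e-1)}{t-1}\right\rfloor .
\]
We claim that $(a,b)$ has a frame of length $s$ whose initial element is congruent to $1$ modulo $\fm\Lambda$.

We run the proof of Proposition \ref{prop:short} with this value of $s$ and with the expression for $b$ in \eqref{eq:euler}. Thus $z_v=t^{-1}\partial b/\partial x_v$ has coefficients of degree $t-1$. Besides (i)--(iii) we maintain the condition
\begin{itemize}
\item[(iv)] $\varphi(C^i)\subseteq\fm^{i(t-1)}\Lambda$ for all $i$,
\end{itemize}
which holds at the start.

Suppose that $\varphi$ satisfies (i)--(iv) and vanishes on $C^{>j}$ for some $j>s$. Then $\nu=j(t-1)$ exceeds $(n+1)(e-1)$, and the cycle $y=\varphi(\eta)$ lies in $\fm^\nu\Lambda$. Lemma \ref{lma:degree}, used in place of Theorem \ref{thm:koszul}, provides the element $w$ of \eqref{eq:step} in $\fm^{\nu-e}\Lambda$. As $t\geq e$, the new cycle $y-\delta w$ again lies in $\fm^\nu\Lambda$, so the step can be repeated. We obtain $\sigma$ with values in $\fm^{\nu-e}\Lambda^{\geq j+1}$. The correction $\sigma\partial$ in \eqref{eq:modify} then maps $C^{j-1}$ into
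\[
\fm^{\nu-e+1}\Lambda\subseteq\fm^{(j-1)(t-1)}\Lambda .
\]
So $\varphi'$ satisfies (iv) as well as (i)--(iii), and the claim follows by descending induction.

By \eqref{eq:euler} and Proposition \ref{prop:short}, the pair $(b,a)$ has a frame of length $N+2-(n+1)$ whose initial element is also congruent to $1$. Proposition \ref{prop:long} gives $s+N+1-n\geq n+1$, that is, $2n-N\leq s$. This is the first inequality.

Since $d\geq 3$, we have $(d-1)(e-1)<t-1$, and hence $(d-1)s<n+1$. Therefore $s\leq\lfloor n/(d-1)\rfloor$, which gives the second inequality.
\end{proof}

\end{document}
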